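\documentclass[10pt]{article}
\usepackage[utf8]{inputenc}
\usepackage{lmodern}
\usepackage[T1]{fontenc}
\usepackage{amsmath,amssymb,amsthm,mathrsfs}
\usepackage[left=2.9cm,right=2.9cm,top=3cm,bottom=3cm]{geometry}
\usepackage{enumitem}
\usepackage{hyperref}

\renewcommand{\Im}{\operatorname{Im}}
\renewcommand{\Re}{\operatorname{Re}}
\renewcommand{\epsilon}{\varepsilon}
\newcommand{\R}{\mathbb{R}}
\newcommand{\B}{\mathcal{B}}
\newcommand{\A}{\mathcal{A}}
\newcommand{\dd}{\,\mathrm{d}}
\newcommand{\Cc}{\mathscr{C}^\infty_{\mathrm{c}}}
\newcommand\blfootnote[1]{\begingroup\renewcommand\thefootnote{}\footnote{#1}\addtocounter{footnote}{-1}\endgroup}

\theoremstyle{plain}
\newtheorem{thm}{Theorem}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\theoremstyle{remark}
\newtheorem{rem}[thm]{Remark}

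\begin{document}

\begin{center}
\large{\textbf{\uppercase{Null-controllability of the radiation and existence of breathers for nonlinear Klein-Gordon equations with a potential}}}
\blfootnote{\textit{Keywords:} breathers, nonlinear Klein-Gordon equation, soliton resolution, bilinear control, moment problem.}
\blfootnote{\textit{MSC2020:} 35B10, 35B40, 35L71, 93B05.}
\vspace{\baselineskip}
\end{center}
\begin{center}
Claude\\
Autonomous unpublished manuscript
\end{center}

\noindent
\textbf{Abstract.} We study the Klein-Gordon equation on $\R^d$, $d\geq1$, with a potential and the nonlinearity $\pm|u|^{p-1}u$. For every $p>1$ which is not an odd integer, we construct smooth, radial, compactly supported potentials for which the equation has a breather: a real, non-stationary, time-periodic solution which decays exponentially in space. In the focusing energy-subcritical case, the potential can be taken arbitrarily small in the Schwartz class. In the defocusing case, this shows that the resolution theorem of Jia, Liu and Xu for the wave equation has no Klein-Gordon analogue for these powers. The proof treats the potential as a control, and uses it to bring the radiation of all the higher harmonics exactly to zero. For the focusing cubic equation on the line, a separate argument gives breathers of every frequency below the mass, with analytic and exponentially decaying potentials.

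\section*{Introduction}

\paragraph{Setting and main results.}
Let $d\geq1$, $p>1$ and $\mu\in\{-1,1\}$. Write $\square=\partial_t^2-\Delta$ and $f(v)=|v|^{p-1}v$. Given a real potential $V=V(x)$ which vanishes at infinity, we consider real-valued solutions of
\begin{equation}\tag{$\ast$}\label{eq_KG}
\square u+u+Vu+\mu f(u)=0\quad\text{in }\R\times\R^d.
\end{equation}
The equation is defocusing if $\mu=1$ and focusing if $\mu=-1$. When $d=1$, radial means even.

\begin{defn}[Breather]
A breather is a solution $u\in\mathscr{C}^2(\R\times\R^d)$ of (\ref{eq_KG}) which is periodic and not constant in $t$, and which satisfies $|u|+|\nabla_{t,x}u|\leq Ce^{-c|x|}$ for some $C,c>0$.
\end{defn}

The obstruction to the existence of breathers is well known. A localized oscillation of frequency $\omega$ close to $1$ generates the harmonics $3\omega,5\omega,\dots$, which all lie in the continuous spectrum. Each of them carries energy to infinity unless an integral of Fermi golden rule type vanishes, so a breather must satisfy infinitely many conditions. The question addressed here is whether this can happen for a pure power and a localized potential. We show that it can.

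Our breathers are modulations of $\sin(\omega t)$ by a slowly varying envelope. Set $c_1=\frac2\pi\int_0^\pi(\sin\tau)^{p+1}\dd\tau$.

\begin{defn}[Admissible pair]\label{def_admissible}
Let $V_0\in\Cc(\R^d)$ be radial, and let $\phi$ be a smooth positive radial function tending to $0$ at infinity. We say that $(V_0,\phi)$ is admissible if
\begin{equation}\label{eq_envelope}
-\Delta\phi+\phi+V_0\phi+\mu c_1\phi^p=0,
\end{equation}
and if the operator $L=-\Delta+1+V_0+\mu pc_1\phi^{p-1}$ is one-to-one on the radial functions of $H^2(\R^d)$.
\end{defn}

Admissible pairs exist for all $d$ and $p$ in the defocusing case. In the focusing energy-subcritical case, there is one with $V_0=0$ (see Lemma \ref{lem_existence}). Our main theorem is the following.

\begin{thm}[Breathers with a compactly supported potential]\label{thm_main}
Assume that $p$ is not an odd integer, and let $(V_0,\phi)$ be admissible. There exists $\epsilon_0>0$ such that for every $\epsilon\in(0,\epsilon_0)$, there is a radial function $W_\epsilon\in\Cc(B(0,1))$ with the following properties.
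\begin{enumerate}[label=(\roman*)]
\item For all $k,N\in\mathbb{N}$, one has $\Vert W_\epsilon\Vert_{\mathscr{C}^k}\leq C_{k,N}\,\epsilon^N$.
\item Equation \textnormal{(\ref{eq_KG})} with $V(x)=\epsilon^2(V_0+W_\epsilon)(\epsilon x)$ has a radial breather
\[u(t,x)=\epsilon^{\frac2{p-1}}\phi(\epsilon x)\sin(\omega t)\big(1+g_\epsilon(\omega t,\epsilon x)\big),\qquad\omega=\sqrt{1-\epsilon^2},\]
where $g_\epsilon$ is $\pi$-periodic in its first variable and $\Vert g_\epsilon\Vert_{L^\infty}\leq C\epsilon^2$.
\end{enumerate}
\end{thm}

The proof uses the singularity of $f$ at $0$. Our second result shows that breathers also occur for an analytic nonlinearity.

\begin{thm}[The cubic equation on the line]\label{thm_cubic}
Assume that $d=1$, $p=3$ and $\mu=-1$. For every $\omega\in(0,1)$, there exist even, real-analytic, exponentially decaying functions $V$, $\mathsf{A}>0$ and $\mathsf{B}>0$ such that
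\[u(t,x)=\frac{\mathsf{A}(x)\sin(\omega t)}{1+\mathsf{B}(x)\sin^2(\omega t)}\]
is a breather of \textnormal{(\ref{eq_KG})}. In addition, $\Vert V\Vert_{L^\infty}=O\big((1-\omega^2)^2\big)$ as $\omega\to1$.
\end{thm}

\begin{rem}
Apart from Theorem \ref{thm_cubic}, we have no result for odd integer powers. In particular, the cubic and quintic equations in $\R^3$ are not covered. In both theorems, the potential depends on the frequency, and nothing is claimed about $V=0$ or about generic potentials.
\end{rem}

\paragraph{Consequences.}
Jia, Liu and Xu \cite{JLX} proved that for the wave equation $\square u+Vu+u^5=0$ in $\R^3$, with any continuous radial potential decaying like $|x|^{-\beta}$, $\beta>2$, every radial finite-energy solution converges to the set of stationary states, modulo a free wave. They point out in their introduction that the corresponding problem for Klein-Gordon equations is open. It can be stated as follows. Let $\Sigma$ be the set of stationary solutions of (\ref{eq_KG}) in $H^1\cap L^{p+1}$.

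\begin{defn}[Resolution property]
Equation (\ref{eq_KG}) has the resolution property if for every global radial solution $u$ which is bounded in $H^1\times L^2$, there is a finite-energy solution $u_{\mathrm{L}}$ of $\square u_{\mathrm{L}}+u_{\mathrm{L}}=0$ such that
\[\inf_{Q\in\Sigma}\big\Vert(u-u_{\mathrm{L}},\partial_tu-\partial_tu_{\mathrm{L}})(t)-(Q,0)\big\Vert_{H^1\times L^2}\xrightarrow{t\to+\infty}0.\]
\end{defn}

\begin{cor}[Failure of the resolution property]\label{cor_main}
Assume that $p$ is not an odd integer.
\begin{enumerate}[label=(\roman*)]
\item If $\mu=1$, there is a radial $V\in\Cc(\R^d)$ for which $\Sigma=\{0\}$ and the resolution property fails.
\item If $\mu=-1$ and $(d-2)p<d+2$, every neighborhood of $0$ in $\mathscr{S}(\R^d)$ contains a radial $V\in\Cc(\R^d)$ for which \textnormal{(\ref{eq_KG})} has a breather and the resolution property fails.
\end{enumerate}
\end{cor}

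\begin{proof}
Let $u$ be given by Theorem \ref{thm_main}, and set $t_k=2\pi k/\omega$. Then $\partial_tu(t_k)=\partial_tu(0)\neq0$, whereas $\partial_tu_{\mathrm{L}}(t_k)\rightharpoonup0$ in $L^2$ for any $u_{\mathrm{L}}$, by the Riemann-Lebesgue lemma. Thus $\partial_t(u-u_{\mathrm{L}})(t_k)$ does not tend to $0$, and the resolution property fails. In case \emph{(i)}, one has $|V|\leq\frac12$ for small $\epsilon$, and testing the stationary equation against the solution gives $\Sigma=\{0\}$. In case \emph{(ii)}, take $V_0=0$. By Theorem \ref{thm_main}-\emph{(i)}, every Schwartz seminorm of $V$ tends to $0$ with $\epsilon$.
\end{proof}

For $d=3$, this covers all the energy-subcritical powers except $p=3$. For $d\geq5$, case \emph{(i)} includes the energy-critical power. In case \emph{(i)}, the operator $-\Delta+V$ that we construct has a negative eigenvalue. In case \emph{(ii)} with $d\geq3$, Hardy's inequality gives $-\Delta+V\geq-\frac12\Delta$ for small $\epsilon$, so the breather does not come from a linear bound state.

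\paragraph{Connection with existing literature.}
Most of the known results go in the direction of non-existence. In the presence of a potential, Sigal \cite{Sigal} showed that linear periodic solutions do not persist under a Fermi golden rule condition. Under conditions of this type, and for smooth nonlinearities, Soffer and Weinstein \cite{SW} and Bambusi and Cuccagna \cite{BC} proved that small solutions decay. Convergence to stationary states for generic equations is part of the conjecture surveyed in \cite{KK}. Without a potential, the non-existence of small breathers in the $\phi^4$ model was predicted by Segur and Kruskal \cite{SK}, and generic non-existence on the line is proved in \cite{GGSZ}. See also \cite{BMW,Denzler} for the rigidity of the sine-Gordon breather, and \cite{KMM} for odd solutions.

The closest existence results are of two kinds. In \cite{BCLS} and \cite{HR}, the coefficients are periodic in $x\in\R$ and are designed so that all the harmonics fall in spectral gaps. This is impossible for a decaying potential. In \cite{Lu,Scheider,MS}, the harmonics lie in the continuous spectrum, but the solutions are allowed to have radiative tails, which have infinite energy. We know of no earlier finite-energy breather for a pure power and a decaying potential, in any dimension. The recent counterexample \cite{CHS} to fixed-profile soliton resolution for the quintic wave equation has a different nature, since it is based on a family of stationary states.

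Our method comes from control theory. Perrin \cite{Perrin} removes the part of a nonlinear Klein-Gordon wave which escapes to infinity by a control, and makes the cancellation exact through local controllability around a reference solution. The latter follows from the exact controllability of the linearized equation, treated as a compact perturbation of the free one, and from a contraction argument. We apply this scheme with the potential as the control and the radiation as the quantity to be brought to zero. No theorem of \cite{Perrin} is used. Heuristically, $|x|$ plays the role of time, as in the spatial dynamics approach of \cite{Weinstein,Lu,GGSZ}, and $V$ is then a bilinear control. From Beauchard and Laurent \cite{BL}, we borrow the idea that a two-sided polynomial bound on the coefficients of a moment problem allows one to avoid a Nash-Moser iteration. The division by $|\xi|^2-\kappa^2$ in Lemma \ref{lem_division} is in the spirit of Agmon \cite{Agmon}. The ansatz of Theorem \ref{thm_cubic} is modelled on the sine-Gordon breather.

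The new point is the source of the two-sided bound. We look for solutions which vanish exactly when $\sin(\omega t)$ does. The singularities of $f(u)$ then stay at fixed times when the control varies, and the $j$-th harmonic of $f(u)$ is governed by that of $f(\sin\tau)$, which has the exact order $j^{-p-1}$. The effect of the control on the $j$-th harmonic and the error terms can therefore be measured with the same weight.

\paragraph{Outline of the article.}
Section 1 introduces the function spaces and the basic linear and nonlinear estimates. In Section 2, we write the equation as a control system, prove that its linearization is exactly controllable, and deduce Theorem \ref{thm_main}. Section 3, which is independent, contains the proof of Theorem \ref{thm_cubic}. Some standard verifications are gathered in two appendices.

\paragraph{Notation.}
We set $J=\{3,5,7,\dots\}$, $\langle n\rangle=1+|n|$ and $\widehat{h}(\xi)=\int e^{-ix\cdot\xi}h(x)\dd x$. The implicit constants in $\lesssim$ may depend on $d$, $p$, $(V_0,\phi)$ and on the indices of the norms. They never depend on $j\in J$, on the frequency $\kappa$, or on the large parameter $\lambda$ of Section 2.

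\section{Preliminaries}

\subsection{Admissible pairs}

The next two lemmas are proved in Appendix \ref{app_envelope}.

\begin{lem}[Existence of admissible pairs]\label{lem_existence}
\
\begin{enumerate}[label=(\roman*)]
\item Let $\mu=1$, and let $V_0\in\Cc(\R^d)$ be radial. If $\int\big(|\nabla v|^2+(1+V_0)v^2\big)\dd x<0$ for some radial $v\in\Cc(\R^d)$, then $(V_0,\phi)$ is admissible for some $\phi$.
\item Let $\mu=-1$ and $(d-2)p<d+2$. Then $(0,\phi)$ is admissible for some $\phi$.
\end{enumerate}
\end{lem}

\begin{lem}[Decay of the envelope]\label{lem_decay}
Let $(V_0,\phi)$ be admissible. For $0<\beta<1<\beta'$, $q\in\R$ and every multi-index $\alpha$, one has
\[e^{-\beta'|x|}\lesssim\phi(x)\lesssim e^{-\beta|x|}\qquad\text{and}\qquad|\partial^\alpha(\phi^q)|\lesssim\phi^q.\]
\end{lem}

Until the end of Section 2, we fix an admissible pair, and we assume that $p$ is not an odd integer.

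\subsection{Function spaces}

Set
\[s=d+3,\qquad\delta=\tfrac18\min(p-1,1),\qquad b=1+4\delta.\]
Fix a radial $\chi\in\Cc(B(0,1))$ equal to $1$ on $B(0,\frac12)$, and define
\[m=\chi\phi^{-p},\qquad I(x)=\int_{\mathbb{S}^{d-1}}e^{(1+2\delta)\sigma\cdot x}\dd\sigma,\qquad\nu=\frac1{\phi I}.\]
Let $\theta$ be the Fourier transform of a real even function of $\Cc((-\frac12,\frac12))$ with integral $1$. It is an even entire function, real on $\R$, with $\theta(0)=1$ and $|\theta(\zeta)|\lesssim e^{|\Im\zeta|/2}$.

We call \emph{weight} a nondecreasing function $\varpi:[0,\infty)\to[1,\infty)$ such that $\varpi(r+r')\leq\varpi(r)\varpi(r')$, and which grows faster than any power of $r$. Its only role is to make the potential $\mathscr{C}^\infty$. Given a weight, we set $w_\sigma(r)=(1+r)^\sigma\varpi(r)$. For $\sigma\geq0$, this function is again nondecreasing and submultiplicative.

\begin{defn}
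Let $\sigma>d$ and $\beta>0$. We denote by $\B^\sigma_\beta$ the Banach space of the functions $h$ on $\R^d$ such that $\widehat{h}(\xi)=h^\sharp(|\xi|)$, where $h^\sharp$ is even and holomorphic on the strip $\{|\Im\zeta|<\beta\}$, real on $\R$, and
\[\Vert h\Vert_{\sigma,\beta}=\sup_{|\Im\zeta|<\beta}w_\sigma(|\Re\zeta|)\,|h^\sharp(\zeta)|<\infty.\]
When $\beta=b$, we write $\Vert h\Vert_\sigma=\Vert h\Vert_{\sigma,b}$.
\end{defn}

The elements of $\B^\sigma_\beta$ are real and radial, and the norm is nondecreasing in $\sigma$ and in $\beta$. The next two lemmas are proved in Appendix \ref{app_spaces}.

\begin{lem}[Choice of the weight]\label{lem_weight}
There exists a weight for which $\phi\in\B^{s+2}_{1-\delta}$, $\phi^{p-1}\in\B^{s+2}_{6\delta}$, $\nu\in\B^{s+2}_\delta$, $V_0,m\in\B^{s+2}_b$, and
\begin{equation}\label{eq_theta}
|\theta(\zeta)|\lesssim\frac1{w_{s+2}(|\Re\zeta|)},\qquad|\Im\zeta|<b.
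\end{equation}
\end{lem}

This weight is fixed from now on.

\begin{lem}[Properties of $\B^\sigma_\beta$]\label{lem_spaces}
Let $\sigma>d$ and $\beta,\beta'>0$.
\begin{enumerate}[label=(\roman*)]
\item One has $|\partial^\alpha h(x)|\lesssim\Vert h\Vert_{\sigma,\beta}\,e^{-\beta|x|}$ for all $\alpha$, and $\Vert\Delta h\Vert_{\sigma,\beta}\lesssim\Vert h\Vert_{\sigma+2,\beta}$.
\item One has $\Vert hh'\Vert_{\sigma,\beta+\beta'}\lesssim\Vert h\Vert_{\sigma,\beta}\Vert h'\Vert_{\sigma,\beta'}$ and $\Vert\nabla h\cdot\nabla h'\Vert_{\sigma,\beta+\beta'}\lesssim\Vert h\Vert_{\sigma+1,\beta}\Vert h'\Vert_{\sigma+1,\beta'}$.
\item If $\beta'>\beta$, the embedding of $\B^{\sigma+2}_{\beta'}$ in $\B^\sigma_\beta$ is compact.
\item One has $\Vert h/\phi\Vert_{s,\delta}\lesssim\Vert h\Vert_s$.
\end{enumerate}
\end{lem}

In particular, $\phi^p\in\B^{s+2}_b$. On the other hand, $\phi\notin\B^\sigma_b$, by \emph{(i)} and Lemma \ref{lem_decay}, since $b>1$. For $\sigma\in\{s,s+1\}$, we set
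\[E^\sigma=\R\phi\oplus\B^\sigma_b,\qquad\Vert\gamma\phi+h\Vert_{E^\sigma}=|\gamma|+\Vert h\Vert_\sigma.\]
This space embeds in $\B^\sigma_{1-\delta}$, so that \emph{(ii)} gives
\begin{equation}\label{eq_gain_decay}
\Vert\phi^{p-1}\psi\Vert_{\sigma,1+5\delta}+\Vert V_0\psi\Vert_{\sigma,1+5\delta}\lesssim\Vert\psi\Vert_{E^\sigma}.
\end{equation}

\subsection{Solutions of the stationary equations}

The first lemma will be applied to the fundamental harmonic, and the second one to the others.

\begin{lem}\label{lem_L}
For $\sigma\in\{s,s+1\}$, the operator $L:E^\sigma\to\B^{\sigma-2}_b$ is an isomorphism.
\end{lem}

\begin{proof}
By (\ref{eq_envelope}) and (\ref{eq_gain_decay}), $k=(1-\Delta)\phi$ belongs to $\B^\sigma_b$. Hence $1-\Delta$ is continuous from $E^\sigma$ to $\B^{\sigma-2}_b$, and it is one-to-one since $E^\sigma\subset H^2$. If $h\in\B^{\sigma-2}_b$ and $h^\sharp(i)=0$, then $h^\sharp(\zeta)/(1+\zeta^2)$ is holomorphic in the strip, so that $(1-\Delta)^{-1}h\in\B^\sigma_b$. As $\phi\notin\B^\sigma_b$, it follows that $k^\sharp(i)\neq0$. For a general $h$, the number $\gamma=h^\sharp(i)/k^\sharp(i)$ is real, and $\gamma\phi+(1-\Delta)^{-1}(h-\gamma k)$ is a preimage of $h$ in $E^\sigma$. Thus $1-\Delta$ is an isomorphism.

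By (\ref{eq_gain_decay}) and Lemma \ref{lem_spaces}-\emph{(iii)}, the operator $L-(1-\Delta)$ is compact from $E^\sigma$ to $\B^{\sigma-2}_b$. Hence $L$ is Fredholm of index $0$. It is one-to-one by Definition \ref{def_admissible}.
\end{proof}

For $\kappa\geq2$, we equip $\B^{s-2}_b$ with the equivalent norm
\[|h|_\kappa=\sup_{|\Im\zeta|<b}\frac{w_s(|\Re\zeta|)}{(1+|\Re\zeta|/\kappa)^2}\,|h^\sharp(\zeta)|.\]
Directly from the definition, one has
\begin{equation}\label{eq_norm_kappa}
|h|_\kappa\leq\Vert h\Vert_s,\qquad|h|_\kappa\leq\kappa^2\Vert h\Vert_{s-2},\qquad w_s(\kappa)|h^\sharp(\kappa)|\leq4|h|_\kappa.
\end{equation}

\begin{lem}[Non-radiating sources]\label{lem_division}
Let $\kappa\geq2$, and let $h\in\B^{s-2}_b$ satisfy $h^\sharp(\kappa)=0$. The formula $Y^\sharp(\zeta)=h^\sharp(\zeta)/(\zeta^2-\kappa^2)$ defines a solution $Y\in\B^s_b$ of $(-\Delta-\kappa^2)Y=h$, and
\[\kappa\Vert Y\Vert_s+\kappa^2\Vert Y\Vert_{s-1}\lesssim|h|_\kappa.\]
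\end{lem}

\begin{proof}
The function $Y^\sharp$ is even and holomorphic in the strip, so it suffices to consider $r=\Re\zeta\geq0$. If $|\zeta-\kappa|\geq\frac12$, then $|\zeta^2-\kappa^2|\gtrsim(1+|r-\kappa|)(r+\kappa)$, and therefore
\begin{equation}\label{eq_division}
w_s(r)|Y^\sharp(\zeta)|\lesssim\frac{r+\kappa}{\kappa^2(1+|r-\kappa|)}\,|h|_\kappa.
\end{equation}
The disc $\{|\zeta-\kappa|\leq\frac12\}$ lies in the strip. On this disc, $w_s(r)$ is comparable to $w_s(\kappa)$ by submultiplicativity, and the fraction in (\ref{eq_division}) is comparable to $1/\kappa$. Thus (\ref{eq_division}) extends to the disc by the maximum principle. The result follows, because $r+\kappa$ is bounded both by $2\kappa(1+|r-\kappa|)$ and by $2(1+r)(1+|r-\kappa|)$.
\end{proof}

\subsection{Basic nonlinear estimates}

The function $f(\sin\tau)$ is odd and changes sign under $\tau\mapsto\tau+\pi$. Hence
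\[f(\sin\tau)=\sum_{j\geq1\text{ odd}}c_j\sin(j\tau),\qquad c_j=\frac2\pi\int_0^\pi(\sin\tau)^p\sin(j\tau)\dd\tau.\]
The following lemma is the only place where we use that $p$ is not an odd integer.

\begin{lem}\label{lem_cj}
For all odd $j\geq1$, one has $j^{-p-1}\lesssim|c_j|\lesssim j^{-p-1}$.
\end{lem}

\begin{proof}
The derivative of $(\sin\tau)^{p+1}\sin((j+1)\tau)$ is
\[\tfrac12(\sin\tau)^p\big((p+j+2)\sin((j+2)\tau)+(p-j)\sin(j\tau)\big).\]
Its integral over $(0,\pi)$ vanishes, so $c_{j+2}=\frac{j-p}{j+p+2}\,c_j$. As $c_1>0$ and $j\neq p$, no $c_j$ is zero. Moreover, $(j+2)^{p+1}c_{j+2}=(1+O(j^{-2}))\,j^{p+1}c_j$, so that $j^{p+1}c_j$ has a finite nonzero limit.
\end{proof}

Let $\A$ be the Banach space of the functions
\[g(\tau,x)=\gamma+\sum_{n\in2\mathbb{Z}}g_n(x)e^{in\tau},\qquad\gamma\in\R,\quad g_n=g_{-n}\in\B^s_\delta,\]
such that $\Vert g\Vert_\A=|\gamma|+\sup_n\langle n\rangle^{p+1}\Vert g_n\Vert_{s,\delta}<\infty$. They are real, bounded and $\pi$-periodic in $\tau$, with $\Vert g\Vert_{L^\infty}\lesssim\Vert g\Vert_\A$.

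\begin{lem}[Basic nonlinear estimates]\label{lem_nonlinear}
\
\begin{enumerate}[label=(\roman*)]
\item Set $R(g)=(1+g)^p-1-pg$. If $g,g'$ are small enough in $\A$, then $R(g),R(g')\in\A$ and
\[\Vert R(g)-R(g')\Vert_\A\lesssim\big(\Vert g\Vert_\A+\Vert g'\Vert_\A\big)\Vert g-g'\Vert_\A.\]
\item For $g\in\A$, one has $\phi^pf(\sin\tau)\,g=\sum_{j\geq1\text{ odd}}\Pi_j(g)\sin(j\tau)$, with $\Vert\Pi_j(g)\Vert_s\lesssim j^{-p-1}\Vert g\Vert_\A$.
\item If $\Vert U_j\Vert_s\leq Kj^{-p-2}$ for all $j\in J$, then $\sum_{j\in J}U_j\sin(j\tau)=\phi\sin(\tau)\,g$, where $g\in\A$ depends linearly on $(U_j)$ and $\Vert g\Vert_\A\lesssim K$.
\end{enumerate}
\end{lem}

\begin{proof}
Since $p+1>1$, one has
\begin{equation}\label{eq_conv}
\sum_{n\in\mathbb{Z}}\langle k-n\rangle^{-p-1}\langle n\rangle^{-p-1}\lesssim\langle k\rangle^{-p-1},\qquad k\in\mathbb{Z}.
\end{equation}
Together with Lemma \ref{lem_spaces}-\emph{(ii)}, this gives $\Vert gg'\Vert_\A\lesssim\Vert g\Vert_\A\Vert g'\Vert_\A$. Then \emph{(i)} follows from the binomial series. Setting $c_{-j}=-c_j$, one finds
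\[\Pi_j(g)=\phi^p\Big(\gamma c_j+\sum_{n\in2\mathbb{Z}}c_{j-n}g_n\Big),\]
and \emph{(ii)} follows from (\ref{eq_conv}), Lemma \ref{lem_cj} and $\phi^p\in\B^s_b$. Finally, for odd $j$, the quotient $\sin(j\tau)/\sin\tau$ is the sum of the $e^{in\tau}$ over the even $n$ with $|n|<j$. Thus, in \emph{(iii)}, $\gamma=0$ and $g_n=\sum_{j\in J,\,j>|n|}U_j/\phi$. Lemma \ref{lem_spaces}-\emph{(iv)} gives $\Vert g_n\Vert_{s,\delta}\lesssim K\langle n\rangle^{-p-1}$.
\end{proof}

The division by $\sin\tau$ in \emph{(iii)} loses one power of $j$. It will be recovered exactly by the factor $\kappa$ in Lemma \ref{lem_division}.

\section{Null-controllability of the radiation}

This section is devoted to Theorem \ref{thm_main}. We rewrite the equation as a system for the harmonics, in which the potential is an unknown. We then solve the linear part of this system, uniformly in $\epsilon$, and we treat the rest by contraction.

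\subsection{The linearized equation}

Set $\omega=\sqrt{1-\epsilon^2}$ and $\lambda=\omega/\epsilon$, so that $\epsilon^{-2}=\lambda^2+1$. We assume throughout that $\lambda\geq1$. With
\[u(t,x)=\epsilon^{\frac2{p-1}}U(\omega t,\epsilon x),\qquad V(x)=\epsilon^2(V_0+W)(\epsilon x),\]
equation (\ref{eq_KG}) becomes
\begin{equation}\label{eq_rescaled}
\lambda^2(\partial_\tau^2U+U)-\Delta U+U+(V_0+W)U+\mu f(U)=0.
\end{equation}
On the harmonic $\sin(j\tau)$, the constant-coefficient part of (\ref{eq_rescaled}) acts as $1-\Delta$ if $j=1$, and as $-\Delta-\kappa_j^2$ if $j\in J$, where $\kappa_j=\sqrt{(j^2-1)\lambda^2-1}$. One has
\begin{equation}\label{eq_gap}
\kappa_j\geq2,\qquad\tfrac12j\lambda\leq\kappa_j\leq j\lambda,\qquad\kappa_{j+2}-\kappa_j\geq2\lambda,\qquad j\in J.
\end{equation}

The controls are indexed by the real sequences $a=(a_j)_{j\in J}$ such that $\Vert a\Vert_\ell=\sup_jw_s(\kappa_j)|a_j|<\infty$. We denote this Banach space by $\ell$. For $a\in\ell$, we define $z_a$ and $W_a$ by
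\[z_a^\sharp(\zeta)=\sum_{j\in J}a_j\big(\theta(\zeta-\kappa_j)+\theta(\zeta+\kappa_j)\big),\qquad W_a=-m\,\Delta z_a.\]

\begin{lem}[The controls]\label{lem_controls}
The functions $z_a$ and $W_a$ are smooth, radial and supported in $\{|x|\leq\frac12\}$, and $\phi^pW_a=-\Delta z_a$. Moreover, for all $k,N\in\mathbb{N}$,
\begin{gather}
\Vert z_a\Vert_s+\Vert W_a\Vert_{s-2}\lesssim\Vert a\Vert_\ell,\qquad\big\Vert\big(z_a^\sharp(\kappa_j)-a_j\big)_{j\in J}\big\Vert_\ell\lesssim\lambda^{-2}\Vert a\Vert_\ell,\label{eq_controls}\\
\Vert W_a\Vert_{\mathscr{C}^k}\leq C_{k,N}\,\lambda^{-N}\Vert a\Vert_\ell.\label{eq_controls_small}
\end{gather}
\end{lem}

\begin{proof}
Let $|\Im\zeta|<b$ and $r=|\Re\zeta|$. By (\ref{eq_theta}) and the inequality $w_s(r)\leq w_s(\kappa_j)w_s(|r-\kappa_j|)$, one has
\[w_s(r)\,|a_j|\,|\theta(\zeta\pm\kappa_j)|\lesssim\Vert a\Vert_\ell\,(1+|r-\kappa_j|)^{-2}.\]
Summing in $j$ and using (\ref{eq_gap}), we get the bound on $z_a$. The bound on $W_a$ follows from Lemma \ref{lem_spaces}. For $\zeta=\kappa_i$, the terms with $j\neq i$ add up to $O(\lambda^{-2}\Vert a\Vert_\ell)$, and the term $j=i$ in $z_a^\sharp(\kappa_i)$ equals $a_i(1+\theta(2\kappa_i))=a_i(1+O(\lambda^{-2}))$. This proves (\ref{eq_controls}).

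The function $z_a^\sharp$ is even and entire, and it is $O(e^{|\Im\zeta|/2})$. By (\ref{eq_zeta}) in Appendix \ref{app_spaces}, $\widehat{z_a}$ extends to an entire function on $\mathbb{C}^d$ which is $O(e^{|\eta|/2})$ at $\xi+i\eta$. The Paley-Wiener-Schwartz theorem gives the support of $z_a$, and $\chi=1$ on this support. Finally, since $\theta$ is rapidly decreasing on $\R$,
\[\Vert z_a\Vert_{\mathscr{C}^{k+2}}\leq C_k\sum_{j\in J}|a_j|\,\kappa_j^{k+d+1}\leq C_k\Vert a\Vert_\ell\sum_{j\in J}\frac{\kappa_j^{k+d+1}}{w_s(\kappa_j)}.\]
As $\varpi$ grows faster than any power, (\ref{eq_controls_small}) follows from (\ref{eq_gap}).
\end{proof}

We look for a solution of (\ref{eq_rescaled}) with $W=W_a$ and
\begin{equation}\label{eq_ansatz}
U=(\phi+\psi)\sin\tau+\sum_{j\in J}(U_j^0+Y_j)\sin(j\tau),\qquad U_j^0=\mu c_j\kappa_j^{-2}\phi^p.
\end{equation}
The unknown is $\Xi=(a,\psi,(Y_j)_{j\in J})$, in the Banach space $X$ defined by the norm
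\[\Vert\Xi\Vert_X=\Vert a\Vert_\ell+\Vert\psi\Vert_{E^s}+\sup_{j\in J}j^{p+1}\big(\kappa_j\Vert Y_j\Vert_s+\kappa_j^2\Vert Y_j\Vert_{s-1}\big).\]
By (\ref{eq_gap}) and Lemma \ref{lem_cj},
\begin{equation}\label{eq_Uj}
\Vert U_j^0\Vert_{s+2}\lesssim\lambda^{-2}j^{-p-3},\qquad\Vert Y_j\Vert_s\lesssim\lambda^{-1}j^{-p-2}\Vert\Xi\Vert_X.
\end{equation}
As $p>1$, the series (\ref{eq_ansatz}) can be differentiated twice term by term, by Lemma \ref{lem_spaces}-\emph{(i)}. Hence $U$ is of class $\mathscr{C}^2$, and $U$ and its derivatives of order at most two decay exponentially in $x$, uniformly in $\tau$.

By (\ref{eq_Uj}) and Lemma \ref{lem_nonlinear}-\emph{(iii)}, one has
\[U=\phi\sin(\tau)\,(1+g),\qquad g=\frac\psi\phi+\tilde g,\]
where $\tilde g=\tilde g(\Xi)\in\A$ is an affine function of $\Xi$. Using also Lemma \ref{lem_spaces}-\emph{(iv)}, one finds
\begin{equation}\label{eq_g}
\Vert\tilde g(0)\Vert_\A\lesssim\lambda^{-2},\qquad\Vert\tilde g(\Xi)-\tilde g(\Xi')\Vert_\A\lesssim\lambda^{-1}\Vert\Xi-\Xi'\Vert_X,\qquad\Vert\psi/\phi\Vert_\A\lesssim\Vert\psi\Vert_{E^s}.
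\end{equation}
Assume that $\Vert\Xi\Vert_X\leq\lambda^{-1}$, with $\lambda$ large. Then $\Vert g\Vert_\A\lesssim\lambda^{-1}$. In particular, $1+g>0$, and so
\[f(U)=\phi^pf(\sin\tau)(1+g)^p=\sum_{j\geq1\text{ odd}}\big(c_j\phi^p+pc_j\phi^{p-1}\psi+N_j\big)\sin(j\tau),\qquad N_j=\Pi_j\big(p\tilde g+R(g)\big).\]
We insert this expansion in (\ref{eq_rescaled}), and we use (\ref{eq_envelope}) and $\kappa_j^2U_j^0=\mu c_j\phi^p$. Thus (\ref{eq_rescaled}) holds if and only if
\begin{equation}\label{eq_linear}
\left\{
\begin{array}{rcll}
L\psi+\phi W_a&=&h_1,&\\[2pt]
(-\Delta-\kappa_j^2)Y_j+\mu c_j\big(p\phi^{p-1}\psi+\kappa_j^{-2}\phi^pW_a\big)&=&h_j,&\quad j\in J,
\end{array}
\right.
\end{equation}
with $h=\mathcal{N}(\Xi)$, where
\begin{equation}\label{eq_N}
\left\{
\begin{array}{rcll}
\mathcal{N}_1(\Xi)&=&-W_a\psi-\mu N_1,&\\[2pt]
\mathcal{N}_j(\Xi)&=&(\Delta-V_0)U_j^0-V_0Y_j-W_aY_j-\mu N_j,&\quad j\in J.
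\end{array}
\right.
\end{equation}

\subsection{Exact controllability for the linearized equation}

Let $Z$ be the space of the families $h=(h_1,(h_j)_{j\in J})$ of elements of $\B^{s-2}_b$ such that
\[\Vert h\Vert_Z=\Vert h_1\Vert_{s-2}+\sup_{j\in J}j^{p+1}|h_j|_{\kappa_j}<\infty.\]
Without a control, the solutions $Y_j$ of (\ref{eq_linear}) have in general a radiative tail. The next proposition states that one sequence $a$ removes all these tails at once.

\begin{prop}\label{prop_control}
For $\lambda$ large enough, there is a linear operator $\mathsf{G}:Z\to X$, with norm bounded independently of $\lambda$, such that $(a,\psi,(Y_j))=\mathsf{G}h$ solves \textnormal{(\ref{eq_linear})} for every $h\in Z$.
\end{prop}

\begin{proof}
The proof has three steps.

\paragraph{Step 1: the moment problem.}
By Lemma \ref{lem_L}, the first equation of (\ref{eq_linear}) is solved by
\[\psi=\psi_a+L^{-1}h_1,\qquad\psi_a=-L^{-1}(\phi W_a),\]
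and $\Vert\psi\Vert_{E^s}\lesssim\Vert a\Vert_\ell+\Vert h\Vert_Z$. Since $\phi^pW_a=-\Delta z_a$, the other equations read $(-\Delta-\kappa_j^2)Y_j=H_j$, with
\[H_j=h_j-\mu c_j\big(p\phi^{p-1}\psi-\kappa_j^{-2}\Delta z_a\big).\]
To apply Lemma \ref{lem_division}, we need $H_j^\sharp(\kappa_j)=0$ for all $j\in J$. As $(\Delta z_a)^\sharp(\kappa_j)=-\kappa_j^2z_a^\sharp(\kappa_j)$, this is equivalent to $\mathcal{M}a=y$, where
\[(\mathcal{M}a)_j=\big(p\phi^{p-1}\psi_a+z_a\big)^\sharp(\kappa_j),\qquad y_j=\frac{h_j^\sharp(\kappa_j)}{\mu c_j}-p\big(\phi^{p-1}L^{-1}h_1\big)^\sharp(\kappa_j).\]
By (\ref{eq_norm_kappa}), the lower bound in Lemma \ref{lem_cj}, and (\ref{eq_gain_decay}), one has $\Vert y\Vert_\ell\lesssim\Vert h\Vert_Z$.

\paragraph{Step 2: the principal part of $\mathcal{M}$.}
Set $m_1=\phi m\in\B^{s+2}_b$. Then $\phi W_a=-m_1\Delta z_a$, and
\[L(m_1z_a)=\phi W_a+e_a,\qquad e_a=z_aLm_1-2\nabla m_1\cdot\nabla z_a.\]
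Lemma \ref{lem_spaces} and (\ref{eq_controls}) give $\Vert e_a\Vert_{s-1}\lesssim\Vert a\Vert_\ell$. Hence $\psi_a=-m_1z_a+L^{-1}e_a$, with $\Vert L^{-1}e_a\Vert_{E^{s+1}}\lesssim\Vert a\Vert_\ell$ by Lemma \ref{lem_L}. Since $\phi^{p-1}m_1z_a=\chi z_a=z_a$, we obtain
\[p\phi^{p-1}\psi_a+z_a=(1-p)z_a+p\phi^{p-1}L^{-1}e_a.\]
The last term has one more derivative than $z_a$. More precisely, (\ref{eq_gain_decay}) yields
\[w_s(\kappa_j)\,\big|\big(\phi^{p-1}L^{-1}e_a\big)^\sharp(\kappa_j)\big|\lesssim\kappa_j^{-1}\Vert a\Vert_\ell.\]
Together with (\ref{eq_controls}), this shows that
\[\Vert\mathcal{M}a-(1-p)a\Vert_\ell\lesssim\lambda^{-1}\Vert a\Vert_\ell.\]
As $p\neq1$, the operator $\mathcal{M}$ is invertible on $\ell$ for large $\lambda$, with a uniformly bounded inverse.

\paragraph{Step 3: conclusion.}
Take $a=\mathcal{M}^{-1}y$. Then $\Vert a\Vert_\ell+\Vert\psi\Vert_{E^s}\lesssim\Vert h\Vert_Z$, and $H_j^\sharp(\kappa_j)=0$ for all $j\in J$. By (\ref{eq_norm_kappa}), (\ref{eq_gain_decay}) and (\ref{eq_controls}),
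\[|H_j|_{\kappa_j}\leq|h_j|_{\kappa_j}+|c_j|\big(p\Vert\phi^{p-1}\psi\Vert_s+\Vert\Delta z_a\Vert_{s-2}\big)\lesssim j^{-p-1}\Vert h\Vert_Z.\]
Lemma \ref{lem_division} provides $Y_j$, with $\kappa_j\Vert Y_j\Vert_s+\kappa_j^2\Vert Y_j\Vert_{s-1}\lesssim j^{-p-1}\Vert h\Vert_Z$. Every step is linear in $h$, so this defines $\mathsf{G}$.
\end{proof}

\subsection{Controllability for the nonlinear equation}

We now prove Theorem \ref{thm_main}. Let $\mathcal{K}$ be the closed ball of $X$ with center $0$ and radius $\lambda^{-1}$. We claim that for large $\lambda$,
\begin{equation}\label{eq_contraction}
\Vert\mathcal{N}(0)\Vert_Z\lesssim\lambda^{-2},\qquad\Vert\mathcal{N}(\Xi)-\mathcal{N}(\Xi')\Vert_Z\lesssim\lambda^{-1}\Vert\Xi-\Xi'\Vert_X,\qquad\Xi,\Xi'\in\mathcal{K}.
\end{equation}
We go through the terms of (\ref{eq_N}), using (\ref{eq_norm_kappa}) and Lemma \ref{lem_spaces}.
\begin{itemize}
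\item The constant term satisfies $\Vert(\Delta-V_0)U_j^0\Vert_s\lesssim\lambda^{-2}j^{-p-1}$, by (\ref{eq_Uj}).
\item The linear term satisfies $\Vert V_0Y_j\Vert_s\lesssim\lambda^{-1}j^{-p-1}\Vert\Xi\Vert_X$, also by (\ref{eq_Uj}).
\item For the bilinear terms, if $\Xi'=(a',\psi',(Y_j'))$, then (\ref{eq_controls}) gives
\begin{align*}
\Vert W_a\psi'\Vert_{s-2}&\lesssim\Vert\Xi\Vert_X\Vert\Xi'\Vert_X,\\
|W_aY_j'|_{\kappa_j}&\lesssim\kappa_j^2\Vert W_a\Vert_{s-2}\Vert Y_j'\Vert_{s-1}\lesssim j^{-p-1}\Vert\Xi\Vert_X\Vert\Xi'\Vert_X.
\end{align*}
Their Lipschitz constant on $\mathcal{K}$ is therefore $O(\lambda^{-1})$.
\item By (\ref{eq_g}) and Lemma \ref{lem_nonlinear}-\emph{(i)}, the map $\Xi\mapsto p\tilde g+R(g)$, from $\mathcal{K}$ to $\A$, is $O(\lambda^{-2})$ at $0$ and has Lipschitz constant $O(\lambda^{-1})$. By Lemma \ref{lem_nonlinear}-\emph{(ii)}, the same is true of $\Xi\mapsto j^{p+1}N_j$, with values in $\B^s_b$, uniformly in $j\geq1$.
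\end{itemize}
This proves (\ref{eq_contraction}).

By Proposition \ref{prop_control} and (\ref{eq_contraction}), for large $\lambda$, the map $\mathsf{G}\circ\mathcal{N}$ is a contraction on $\mathcal{K}$, and it sends $\mathcal{K}$ into a ball of radius $O(\lambda^{-2})$. Its fixed point $\Xi$ solves (\ref{eq_linear}) with $h=\mathcal{N}(\Xi)$. Hence the function $U$ defined by (\ref{eq_ansatz}) is a classical solution of (\ref{eq_rescaled}), with $W=W_a$.

Set $W_\epsilon=W_a$ and $g_\epsilon=g$, and recall that $\epsilon\lambda\to1$ as $\epsilon\to0$. Property \emph{(i)} follows from (\ref{eq_controls_small}). By (\ref{eq_g}), one has $\Vert g\Vert_{L^\infty}\lesssim\lambda^{-2}$. Thus $U=\phi\sin(\tau)(1+g)$ is not constant in $\tau$, and we have already seen that it decays exponentially with its derivatives. Returning to $u$, we get \emph{(ii)}. \qed

\section{The cubic equation on the line}

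If $p=3$, then $c_j=0$ for $j\geq5$, and Proposition \ref{prop_control} is not available. To prove Theorem \ref{thm_cubic}, we use instead an ansatz for which the infinitely many conditions reduce to three. We first construct a $2\pi$-periodic solution of
\begin{equation}\label{eq_cubic}
\partial_t^2v-\partial_x^2v+M(x)v-v^3=0,
\end{equation}
and we rescale at the end.

\paragraph{Step 1: reduction to a differential equation.}
Let $A,B$ be positive functions of $x$. Set
\[\rho=\sin^2t,\qquad D=1+B\rho,\qquad v=\frac{A\sin t}D,\qquad S=B''+\frac{2A'B'}A.\]
A direct computation gives
\begin{align*}
\partial_t^2v&=\frac{A\sin t}{D^3}\Big(-(1+6B)+(6B+2B^2)\rho-B^2\rho^2\Big),\\
\partial_x^2v&=\frac{A\sin t}{D^3}\Big(\frac{A''}AD^2-S\rho D+2B'^2\rho^2\Big),\qquad v^3=\frac{A\sin t}{D^3}\,A^2\rho.
\end{align*}
Thus (\ref{eq_cubic}) amounts to the vanishing of a polynomial of degree two in $\rho$. Its three coefficients vanish if and only if
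\begin{equation}\label{eq_three}
M=\frac{A''}A+1+6B,\qquad A^2=8B+14B^2+S,\qquad S=\frac{2B'^2}B-6B^2.
\end{equation}
The first equation defines $M$. Write $B=e^{-2y}$ and $G=1+B+y'^2$. Given the third equation, the second one is $A^2=8BG$, and we take it as the definition of $A$. Then $S=B(8y'^2-2y''-2y'G'/G)$, so that the third equation becomes $(Gy')'=3BG$. Since $G'=2y'(y''-B)$, this is
\begin{equation}\label{eq_ode}
y''=B\,\Phi(B,y'^2),\qquad\Phi(B,q)=\frac{3+3B+5q}{1+B+3q}.
\end{equation}

\paragraph{Step 2: a decaying solution.}
For $B,q\geq0$, one has $\frac53\leq\Phi\leq3$. Fix $B_0>0$, and solve (\ref{eq_ode}) with $e^{-2y(0)}=B_0$ and $y'(0)=0$. The solution is even, analytic and strictly convex, and it is global since $0<y''\leq3B_0$. It grows at least linearly at infinity, so $B$ decays exponentially.

As $(y'^2)'=-\Phi(B,y'^2)B'$, one has $y'^2=q(B)$, where $q$ is the smooth solution on $[0,B_0]$ of
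\[\frac{\mathrm{d}q}{\mathrm{d}B}=-\Phi(B,q),\qquad q(B_0)=0.\]
In particular, $y'$ is bounded. Set $k^2=q(0)$. This number depends continuously on $B_0$, and $\frac53B_0\leq k^2\leq3B_0$. Hence $k^2$ takes every positive value as $B_0$ varies.

\paragraph{Step 3: the potential.}
Set $\Psi=2/(1+B+3q)$, so that $\Phi-1=G\Psi$. We view $q$, $\Phi$ and $\Psi$ as functions of $B\in[0,B_0]$. One has $A'/A=-y'(1-B\Psi)$, so $A$, $A'$ and $B'$ decay exponentially. Differentiating again, one finds
\begin{equation}\label{eq_A}
\frac{A''}A=q(1-B\Psi)^2-B\Phi(1-B\Psi)-2qB\frac{\mathrm{d}}{\mathrm{d}B}(B\Psi).
\end{equation}
By (\ref{eq_three}), $M$ is therefore a smooth function of $B\in[0,B_0]$, equal to $1+k^2$ at $B=0$. Hence $M-1-k^2$ decays exponentially in $x$.

If $B_0\leq1$, then $\Phi=3+O(B_0)$ and $q=k^2-3B+O(B_0^2)$, while $\Psi$ and its derivative are bounded. Thus (\ref{eq_A}) gives $A''/A=k^2-6B+O(B_0^2)$, that is, $M-1-k^2=O(k^4)$.

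Given $\omega\in(0,1)$, choose $B_0$ such that $\omega^2(1+k^2)=1$. Then $u(t,x)=\omega v(\omega t,\omega x)$ is a breather of (\ref{eq_KG}), with $V(x)=\omega^2\big(M(\omega x)-1-k^2\big)$. Since $k^2=(1-\omega^2)/\omega^2$, Theorem \ref{thm_cubic} is proved. \qed

\appendix

\section{Proof of Lemma \ref{lem_existence} and of Lemma \ref{lem_decay}}\label{app_envelope}

\begin{proof}[Proof of Lemma \ref{lem_existence}]
For \emph{(i)}, consider
\[\mathcal{J}(v)=\int_{\R^d}\Big(\frac12|\nabla v|^2+\frac12(1+V_0)v^2+\frac{c_1}{p+1}|v|^{p+1}\Big)\dd x\]
on the radial functions of $H^1\cap L^{p+1}$. As $V_0$ has compact support, $\mathcal{J}$ is coercive and weakly lower semicontinuous. Its infimum is negative by assumption, so it has a nonzero minimizer $\phi$. If $c_1K^{p-1}>\Vert V_0\Vert_{L^\infty}$, replacing $\phi$ by $\min(|\phi|,K)$ does not increase $\mathcal{J}$. We may thus assume that $0\leq\phi\leq K$. The function $\phi$ solves (\ref{eq_envelope}). By elliptic regularity and Harnack's inequality, it is positive, smooth and globally Lipschitz. Being in $L^2$, it tends to $0$ at infinity.

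For $v\in\Cc(\R^d)$, equation (\ref{eq_envelope}) gives
\[\langle Lv,v\rangle=\int\phi^2\big|\nabla(v/\phi)\big|^2\dd x+(p-1)c_1\int\phi^{p-1}v^2\dd x.\]
By density, $\langle Lv,v\rangle>0$ for all nonzero $v\in H^2$, so $L$ is one-to-one.

For \emph{(ii)}, we use the following known result (see \cite{Kwong} and \cite[Lemma 2.1]{CGNT}). If $p>1$ and $(d-2)p<d+2$, the equation $-\Delta Q+Q=Q^p$ has a smooth positive radial solution which tends to $0$ at infinity, and the kernel of $-\Delta+1-pQ^{p-1}$ in $L^2$ is spanned by $\partial_1Q,\dots,\partial_dQ$. This kernel contains no nonzero radial function, so $\phi=c_1^{-1/(p-1)}Q$ is suitable.
\end{proof}

\begin{proof}[Proof of Lemma \ref{lem_decay}]
One has $\Delta\phi=P\phi$, where $P$ is bounded and tends to $1$ at infinity. Outside a large ball, $e^{-\beta|x|}$ is a supersolution and $e^{-\beta'|x|}$ is a subsolution for $-\Delta+P$. The maximum principle gives the first two bounds. By Harnack's inequality, the functions $v=\phi(x+\cdot)/\phi(x)$ are bounded above and below on the unit ball, uniformly in $x$. They solve
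\[\Delta v=\big(1+V_0(x+\cdot)\big)v+\mu c_1\phi(x)^{p-1}v^p.\]
By interior elliptic estimates, each derivative of $v$ at $0$ is bounded uniformly in $x$. The same then holds for $v^q$, which is the last bound.
\end{proof}

\section{Proof of Lemma \ref{lem_weight} and of Lemma \ref{lem_spaces}}\label{app_spaces}

\begin{proof}[Proof of Lemma \ref{lem_weight}]
Let $(h,\beta)$ be one of the pairs $(\phi,1-\delta)$, $(\phi^{p-1},6\delta)$, $(\nu,\delta)$, $(V_0,b)$, $(m,b)$. All the derivatives of $h$ are $O(e^{-\beta'|x|})$, for some $\beta'>\beta$. This follows from Lemma \ref{lem_decay}, using $6\delta<p-1$ for $\phi^{p-1}$, and using $|\partial^\alpha I|\lesssim I$ and $I\gtrsim e^{(1+\frac32\delta)|x|}$ for $\nu$. Thus $h^\sharp(\zeta)=\int e^{-i\zeta x_1}h(x)\dd x$ is even, holomorphic and rapidly decreasing in the strip $\{|\Im\zeta|<\beta\}$. So is $\theta$, with $\beta=b$.

Let $F(r)$ be $(1+r)^{s+2}$ times the supremum of the moduli of these six functions, over the points of their strips with $|\Re\zeta|=r$. Then $F$ is bounded and rapidly decreasing, and we need a weight such that $F\varpi$ is bounded. Set $\varpi_0=1$ and $\varpi_n(r)=(1+r/K_n)\varpi_{n-1}(r)$, where $K_n\geq2^n$ is so large that $rF(r)\varpi_{n-1}(r)\leq2^{-n}K_n$ for all $r$. Then $F\varpi_n\leq F+1$ for all $n$. The limit $\varpi(r)=\prod_{n\geq1}(1+r/K_n)$ is a weight, and $F\varpi\leq F+1$.
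\end{proof}

\begin{proof}[Proof of Lemma \ref{lem_spaces}]
Let $\xi,\eta\in\R^d$, and let $\zeta\in\mathbb{C}$ satisfy $\zeta^2=\sum_k(\xi_k+i\eta_k)^2$. Since $|\zeta|^2\leq|\xi|^2+|\eta|^2$ and $\Re(\zeta^2)=|\xi|^2-|\eta|^2$, one has
\begin{equation}\label{eq_zeta}
|\Im\zeta|\leq|\eta|,\qquad|\Re\zeta|\geq|\xi|-|\eta|.
\end{equation}
For $h\in\B^\sigma_\beta$, the even function $h^\sharp$ is a holomorphic function of $\zeta^2$. Hence $\widehat{h}$ extends holomorphically to the tube $\{|\eta|<\beta\}$, with
\begin{equation}\label{eq_tube}
|\widehat{h}(\xi+i\eta)|\lesssim\frac{\Vert h\Vert_{\sigma,\beta}}{w_\sigma(|\xi|)}.
\end{equation}
Shifting the contour in the inversion formula, we see that $\widehat{h}(\cdot+i\eta)$ is the Fourier transform of $e^{\eta\cdot x}h$. As $\varpi$ grows faster than any power, $e^{\eta\cdot x}\partial^\alpha h$ is bounded by $C_\alpha\Vert h\Vert_{\sigma,\beta}$, uniformly in $|\eta|<\beta$. This gives the first part of \emph{(i)}. The second part follows from $(\Delta h)^\sharp=-\zeta^2h^\sharp$.

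For \emph{(ii)}, the product $hh'$ is radial and is $O(e^{-(\beta+\beta')|x|})$. Thus $(hh')^\sharp(\zeta)=\widehat{hh'}(\zeta e_1)$ is even and holomorphic for $|\Im\zeta|<\beta+\beta'$, where $e_1$ is the first basis vector. Write $\zeta e_1=\xi+i\eta+i\eta'$, with $|\eta|<\beta$ and $|\eta'|<\beta'$. Then $(hh')^\sharp(\zeta)$ is a constant times the convolution of $\widehat{h}(\cdot+i\eta)$ and $\widehat{h'}(\cdot+i\eta')$, evaluated at $\xi$. The estimate follows from (\ref{eq_tube}), the submultiplicativity of $\varpi$, and
\[\int_{\R^d}(1+|\xi-\xi'|)^{-\sigma}(1+|\xi'|)^{-\sigma}\dd\xi'\lesssim(1+|\xi|)^{-\sigma},\qquad\sigma>d.\]
The same argument applies to $\nabla h\cdot\nabla h'$, each derivative costing one power of $1+|\xi|$ in (\ref{eq_tube}).

For \emph{(iii)}, take a bounded sequence in $\B^{\sigma+2}_{\beta'}$. By Montel's theorem, along a subsequence, the functions $h^\sharp$ converge uniformly on $\{|\Re\zeta|\leq r,\ |\Im\zeta|\leq\beta\}$, for every $r$. The region $\{|\Re\zeta|>r\}$ contributes $O(r^{-2})$ to the norm of $\B^\sigma_\beta$, so the subsequence converges in this space.

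For \emph{(iv)}, note that if $|\Im\zeta|<2\delta$, then
\[(Ih)^\sharp(\zeta)=\int_{\mathbb{S}^{d-1}}\widehat{h}\big(\zeta e_1+i(1+2\delta)\sigma\big)\dd\sigma.\]
Since $b=1+4\delta$, (\ref{eq_tube}) gives $\Vert Ih\Vert_{s,2\delta}\lesssim\Vert h\Vert_s$. It remains to write $h/\phi=\nu\,Ih$, and to use \emph{(ii)} and $\nu\in\B^s_\delta$.
\end{proof}

\begin{thebibliography}{99}

\bibitem{Agmon} S. Agmon, \emph{Spectral properties of Schr\"odinger operators and scattering theory}, Ann. Scuola Norm. Sup. Pisa Cl. Sci. (4) 2 (1975).

\bibitem{BC} D. Bambusi and S. Cuccagna, \emph{On dispersion of small energy solutions to the nonlinear Klein Gordon equation with a potential}, Amer. J. Math. 133 (2011).

\bibitem{BL} K. Beauchard and C. Laurent, \emph{Local controllability of 1D linear and nonlinear Schr\"odinger equations with bilinear control}, J. Math. Pures Appl. 94 (2010).

\bibitem{BMW} B. Birnir, H. P. McKean and A. Weinstein, \emph{The rigidity of sine-Gordon breathers}, Comm. Pure Appl. Math. 47 (1994).

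\bibitem{BCLS} C. Blank, M. Chirilus-Bruckner, V. Lescarret and G. Schneider, \emph{Breather solutions in periodic media}, Comm. Math. Phys. 302 (2011).

\bibitem{CGNT} S.-M. Chang, S. Gustafson, K. Nakanishi and T.-P. Tsai, \emph{Spectra of linearized operators for NLS solitary waves}, SIAM J. Math. Anal. 39 (2007).

\bibitem{CHS} X. Chen, J. Holmer and S. Shen, \emph{A counterexample to fixed-profile soliton resolution for the three-dimensional quintic wave equation}, arXiv:2611.17291.

\bibitem{Denzler} J. Denzler, \emph{Nonpersistence of breather families for the perturbed sine Gordon equation}, Comm. Math. Phys. 158 (1993).

\bibitem{GGSZ} O. M. L. Gomide, M. Guardia, T. M. Seara and C. Zeng, \emph{On small breathers of nonlinear Klein-Gordon equations via exponentially small homoclinic splitting}, Invent. Math. (2025).

\bibitem{HR} A. Hirsch and W. Reichel, \emph{Real-valued, time-periodic localized weak solutions for a semilinear wave equation with periodic potentials}, Nonlinearity 32 (2019).

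\bibitem{JLX} H. Jia, B. Liu and G. Xu, \emph{Long time dynamics of defocusing energy critical $3+1$ dimensional wave equation with potential in the radial case}, Comm. Math. Phys. 339 (2015), arXiv:1403.5696.

\bibitem{KK} A. I. Komech and E. A. Kopylova, \emph{Attractors of nonlinear Hamiltonian partial differential equations}, Russian Math. Surveys 75 (2020).

\bibitem{KMM} M. Kowalczyk, Y. Martel and C. Mu\~noz, \emph{Nonexistence of small, odd breathers for a class of nonlinear wave equations}, Lett. Math. Phys. 107 (2017).

\bibitem{Kwong} M. K. Kwong, \emph{Uniqueness of positive solutions of $\Delta u-u+u^p=0$ in $\R^n$}, Arch. Rational Mech. Anal. 105 (1989).

\bibitem{Lu} N. Lu, \emph{Small generalized breathers with exponentially small tails for Klein-Gordon equations}, J. Differential Equations 256 (2014).

\bibitem{MS} R. Mandel and D. Scheider, \emph{Variational methods for breather solutions of nonlinear wave equations}, Nonlinearity 34 (2021).

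\bibitem{Perrin} T. Perrin, \emph{Local controllability around a regular solution and null-controllability of scattering solutions for semilinear wave equations}, arXiv preprint (2023), accepted in J. Differential Equations.

\bibitem{Scheider} D. Scheider, \emph{Breather solutions of the cubic Klein-Gordon equation}, Nonlinearity 33 (2020).

\bibitem{SK} H. Segur and M. D. Kruskal, \emph{Nonexistence of small-amplitude breather solutions in $\phi^4$ theory}, Phys. Rev. Lett. 58 (1987).

\bibitem{Sigal} I. M. Sigal, \emph{Non-linear wave and Schr\"odinger equations I. Instability of periodic and quasiperiodic solutions}, Comm. Math. Phys. 153 (1993).

\bibitem{SW} A. Soffer and M. I. Weinstein, \emph{Resonances, radiation damping and instability in Hamiltonian nonlinear wave equations}, Invent. Math. 136 (1999).

\bibitem{Weinstein} A. Weinstein, \emph{Periodic nonlinear waves on a half-line}, Comm. Math. Phys. 99 (1985).

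\end{thebibliography}

\end{document}
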